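\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\I}{\mathbf I}
\newcommand{\e}{\operatorname{e}}

\title{Rates of order $N^{-1}$ in the CLT on nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y_N$ be the normalized product of $N$ i.i.d.\ centered random elements
of a noncommutative stratified Lie group, and let $Y$ be its limit in law.
For a smooth homogeneous norm $p$ with a curved unit sphere, we consider
\[
\Delta_N=\sup_r\bigl|\P\{p(Y_N)\le r\}-\P\{p(Y)\le r\}\bigr|.
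\]
Assuming only finite moments and a nondegenerate covariance, we prove that
$\Delta_N=\mathcal O(N^{-1})$ on every such group except the three-dimensional
Heisenberg group. No Cram\'er condition is imposed, so that random walks on
discrete subgroups are included. On the exceptional group,
$\Delta_N=\mathcal O(N^{-1}\log N)$, and $N\Delta_N$ may tend to infinity.
Together with the known commutative case, this determines all stratified
groups on which the rate $N^{-1}$ holds for Euclidean unit balls.
\end{abstract}

\section{Introduction}

Let $\G$ be a stratified nilpotent Lie group of dimension $n$ and step $s$.
We identify it, by the exponential map, with its Lie algebra
\[
V_1\oplus\cdots\oplus V_s,\qquad [V_1,V_j]=V_{j+1},\quad V_s\ne0,\quad V_{s+1}=0.
\]
Thus the unit element is $0$, and $y\in\G$ has components $y^{(j)}\in V_j$.
Put $d=\dim V_1$, and fix a scalar product for which the layers $V_j$ are
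orthogonal. For real $r\ne0$, the dilation $\delta_r$ multiplies $y^{(j)}$
by $r^j$. It is an automorphism of $\G$.

Let $X,X_1,X_2,\ldots$ be i.i.d.\ random elements of $\G$. We always assume that
\begin{equation}\label{ass}
\E X^{(1)}=0,\qquad \operatorname{cov}X^{(1)}\text{ is nondegenerate},\qquad
\E|X|^k<\infty\quad\text{for all }k.
\end{equation}
The normalized products
\[
Y_N=\delta_{N^{-1/2}}(X_1X_2\cdots X_N)
\]
converge in law to the value $Y$ at time one of a left-invariant diffusion on
$\G$; see Cr\'epel and Raugi (1978).

A \emph{gauge} is a continuous function $p$ on $\G$, positive and $C^\infty$
outside $0$, with $p(\delta_ry)=rp(y)$ for $r>0$. It is \emph{even} if
$p\circ\delta_{-1}=p$. We call $p$ \emph{curved} if the sphere $\{p=1\}$ has
nonzero Gaussian curvature at each point where its normal belongs to $V_1$.
Nothing is required at the other points. Set
\[
\Delta_N=\sup_{r}\bigl|\P\{p(Y_N)\le r\}-\P\{p(Y)\le r\}\bigr|.
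\]

\begin{theorem}\label{T1}
Suppose that $\G$ is noncommutative, $n\ge4$, and $p$ is even and curved. Then
\[
\Delta_N\le C/N,
\]
where $C$ depends only on $\G$, $p$ and the distribution of $X$.
\end{theorem}

There is just one noncommutative group with $n\le3$, the Heisenberg group
$\mathbb H$ of dimension three. It is a true exception.

\begin{theorem}\label{T2}
Let $\G=\mathbb H$, and let $p$ be even and curved. Then
$\Delta_N=\mathcal O(N^{-1}\log N)$. If $\{p\le1\}$ is a Euclidean ball centered
at $0$, then there is a finitely supported $X$ satisfying \eqref{ass} for which
$N\Delta_N\to\infty$.
\end{theorem}

Two standard norms satisfy the assumptions. One is the Kor\'anyi norm
$(|y^{(1)}|^4+c|y^{(2)}|^2)^{1/4}$ on the Heisenberg groups. The other is the
gauge whose unit ball is a Euclidean ball centered at $0$. It exists on every
$\G$, and it defines an invariant metric if the ball is small; see Hebisch and
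Sikora (1990).

\begin{corollary}\label{C}
Let $\{p\le1\}$ be a Euclidean ball centered at $0$. The relation
$\Delta_N=\mathcal O(N^{-1})$ holds for all $X$ satisfying \eqref{ass} if and
only if $\G$ is none of the five groups $\R,\R^2,\R^3,\R^4,\mathbb H$.
\end{corollary}

In general the order $N^{-1}$ cannot be improved; an example is given at the end
of Section~\ref{s4}.

For $\G=\R^d$, Esseen (1945) obtained the rate $N^{-d/(d+1)}$. The rate $N^{-1}$
is due to Bentkus and G\"otze (1997) for $d\ge9$ and to G\"otze and Zaitsev
(2014) for $d\ge5$. On stratified groups, rates of convergence were studied by
Pap (1991) and by Bentkus and Pap (1996), who obtained bounds of order
$N^{-1/2}$ for the balls of certain homogeneous norms. Local limit theorems were
proved by Breuillard (2005), Diaconis and Hough (2021) and Hough (2019).
B\'enard and Breuillard (2023a, 2023b) established central and local limit
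theorems on arbitrary simply connected nilpotent groups, with rates for smooth
test functions. To our knowledge, the rate $N^{-1}$ for balls has not been
obtained on noncommutative groups without smoothness assumptions on the
distribution. The related problem of counting lattice points in Heisenberg balls
was treated by Garg, Nevo and Taylor (2015).

Two questions are not settled here. We use many more moments than the four
which suffice in $\R^d$, and we do not find the exact order of $\Delta_N$ on
$\mathbb H$.

Let us outline the proof. As in Esseen (1945), we combine the decay of the
Fourier transform of a ball with the separation of the peaks of a characteristic
function. In $\R^d$ these peaks may occur in all directions, at mutual distances
of order $\sqrt N$. Lemma~\ref{key} shows that on $\G$, up to frequencies of
order $N$, they are confined to the subspace $V_1$. The loss of at least one
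dimension is just enough to reach $N^{-1}$. The idea that commutators force such
a decay appears in the papers on local limit theorems cited above. We need a form
of it which is uniform in the frequency along $V_1$ and loses no factor
$N^\varepsilon$ or $\log N$. It is proved in Sections~\ref{s6} and~\ref{s7}, after
the theorems have been derived from it in Sections~\ref{s3}--\ref{s5}.

\section{Results}\label{s2}

From now on $\G$ is noncommutative, unless stated otherwise. Thus $s\ge2$ and
$2\le d\le n-1$. Write $D=\sum_jj\dim V_j$ and $\e\{x\}=\exp\{ix\}$. The
\emph{degree} of a polynomial on $\G$, or on a power of $\G$, is computed by
giving weight $j$ to the coordinates in $V_j$. The $j$th component of a product
is homogeneous of degree $j$ in the factors, and
\begin{equation}\label{bch}
(xy)^{(j)}=x^{(j)}+y^{(j)}+\text{a polynomial in the components of index less than }j.
\end{equation}

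By $c,c_0,c_1$ we denote small positive constants. These, and the constants
implied by $\ll$, $\asymp$ and $\mathcal O$, may depend on $\G$, $p$, the
distribution of $X$ and on fixed exponents, multi-indices and polynomials. They
never depend on $N$. The letter $B$ stands for an arbitrarily large exponent.

A frequency $\xi$ is written as $\xi=(u,\eta)$, where $u=\xi^{(1)}$ and
$\eta=(\xi^{(2)},\ldots,\xi^{(s)})$. We put
\[
\widehat f(\xi)=\int f(y)\e\{\langle\xi,y\rangle\}\,dy,\qquad
\varphi_N(\xi)=\E\e\{\langle\xi,Y_N\rangle\},\qquad h=N^{-1/2}.
\]

The main result allows gauges which are not even, and spheres which are only
partly curved.

\begin{theorem}\label{main}
There are Schwartz functions $q_0,q_1$ on $\G$, determined by the distribution
of $X$, such that $q_0$ is the density of $Y$, $q_1\circ\delta_{-1}=-q_1$, and
the following holds. Let $p$ be a gauge, and let $m\ge d$. Suppose that
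$\{p=1\}$ has at least $m$ nonzero principal curvatures at each point where its
normal belongs to $V_1$. Then, for $N\ge2$,
\[
\sup_r\biggl|\P\{p(Y_N)\le r\}-\int_{p\le r}\bigl(q_0+N^{-1/2}q_1\bigr)\,dy\biggr|
\ll\begin{cases}N^{-1},&m\ge3,\\ N^{-1}\log N,&m=2.\end{cases}
\]
\end{theorem}

If $p$ is even, the integral of $q_1$ vanishes. If $p$ is curved, we may take
$m=n-1\ge d$. This gives Theorem~\ref{T1} and the upper bound in
Theorem~\ref{T2}.

For Corollary~\ref{C} it remains to consider $\G=\R^d$. G\"otze and Zaitsev
(2014, Theorem~1.1) proved that, for $d\ge5$, a nondegenerate quadratic form of
a normalized sum of centered i.i.d.\ vectors with nondegenerate covariance and
finite fourth moment is within $\mathcal O(N^{-1})$ of its Gaussian counterpart
in the uniform distance. For $d\le4$, take a lazy simple random walk on $\Z^d$.
By the local limit theorem, $\P\{|Y_N|^2=1\}\gg r_d(N)N^{-d/2}$, where $r_d(N)$
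counts the representations of $N$ as a sum of $d$ squares. It is classical that
$r_d(N)N^{1-d/2}$ is unbounded for $d\le4$. Hence so is $N\Delta_N$.

\section{Auxiliary lemmas}\label{s3}

Let $\psi$ be the characteristic function of $X^{(1)}$. Define $\rho(u)\ge0$ by
\[
\rho(u)^2=N\bigl(1-|\psi(hu)|^2\bigr)
=\frac N2\,\E\bigl|1-\e\{h\langle u,X_1^{(1)}-X_2^{(1)}\rangle\}\bigr|^2.
\]
The second expression and \eqref{ass} show that
\begin{equation}\label{rho}
\rho(u\pm u')\le\rho(u)+\rho(u'),\qquad \rho(u)\ll|u|,\qquad
\rho(u)\gg|u|\quad\text{for }|u|\le c_0\sqrt N.
\end{equation}

\begin{lemma}\label{space}
The integral of $(1+\rho(u))^{-d-1}$ over any cube in $V_1$ of side $\sqrt N$
is $\mathcal O(1)$.
\end{lemma}

\begin{proof}
It is enough to consider a closed ball of diameter $c_0\sqrt N$. Let $u_0$
minimize $\rho$ on it. By \eqref{rho}, $|u-u_0|\ll\rho(u-u_0)\le2\rho(u)$ on this
ball.
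\end{proof}

\begin{lemma}\label{mom}
For every $k$, we have $\sup_N\E|Y_N|^k<\infty$.
\end{lemma}

\begin{proof}
Let $Sf(y)=\E f(yX)$. Since $\E X^{(1)}=0$, the operator $S-1$ lowers the degree
of a polynomial by at least two. Expanding $S^N=(1+(S-1))^N$, we see that
$\E f(X_1\cdots X_N)\ll N^{l/2}$ if $f$ has degree $l$. Apply this to even powers
of the coordinates.
\end{proof}

In Sections~\ref{s6} and~\ref{s7}, using only \eqref{rho} and Lemma~\ref{mom},
we prove Lemma~\ref{key}. It gives, if $c_0$ is small enough,
\begin{equation}\label{decay}
|\partial^\alpha\varphi_N(u,\eta)|\ll(1+\rho(u)+|\eta|)^{-B}
\qquad\text{for all }u\text{ and }|\eta|\le c_0N.
\end{equation}

\begin{lemma}\label{edge}
There are Schwartz functions $q_0,q_1,q_2$ such that $q_0$ is the density of
$Y$, $q_1\circ\delta_{-1}=-q_1$, and, for some $A=A(\alpha)$ and all $\xi$,
\begin{equation}\label{exp}
\partial^\alpha\bigl(\varphi_N-\widehat q_0-h\widehat q_1-h^2\widehat q_2\bigr)(\xi)
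\ll h^3(1+|\xi|)^A.
\end{equation}
Moreover, the function $R_N=\varphi_N-\widehat q_0-h\widehat q_1$ satisfies
\begin{equation}\label{low}
\partial^\alpha R_N(\xi)\ll N^{-1}(1+|\xi|)^{-B}
\qquad\text{for }|u|\le c_0\sqrt N,\ |\eta|\le c_0N.
\end{equation}
\end{lemma}

\begin{proof}
We first use the argument of Talay and Tubaro (1990). Let $f$ be a smooth
function all of whose derivatives grow at most polynomially, and put
$S_hf(y)=\E f(y\,\delta_hX)$. Taylor's formula in $h$ gives
\[
S_hf=f+h^2L_2f+h^3L_3f+h^4L_4f+\mathcal O(h^5),
\]
with a remainder of polynomial growth. Here $L_j$ is a left-invariant
differential operator, homogeneous of degree $j$. If elements of the Lie algebra
are viewed as vector fields, then $L_2=\frac12\E(X^{(1)})^2+\E X^{(2)}$. This is
the generator of the limiting diffusion. Its coordinates are iterated stochastic
integrals and have all moments. Hence its semigroup preserves our class of
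functions, and Duhamel's formula solves, for $0\le t\le1$, the equations
\begin{gather*}
(\partial_t-L_2)v_0=0,\qquad(\partial_t-L_2)v_1=L_3v_0,\\
(\partial_t-L_2)v_2=L_3v_1+\bigl(L_4-\tfrac12L_2^2\bigr)v_0,
\end{gather*}
with initial values $f,0,0$. They are chosen so that $v=v_0+hv_1+h^2v_2$
satisfies
\begin{equation}\label{step}
v(t+h^2,\cdot)-S_hv(t,\cdot)=\mathcal O(h^5).
\end{equation}

Take $f(y)=\e\{\langle\xi,y\rangle\}$ and put $\phi_j(\xi)=v_j(1,0)$. Every
derivative of $v_j$ in $(t,y,\xi)$ is bounded by a polynomial in $|y|$ and
$|\xi|$. So is every $\xi$-derivative of the remainder in \eqref{step}, after
division by $h^5$. We sum \eqref{step} along the $N=h^{-2}$ steps of the walk and
use Lemma~\ref{mom}. This proves \eqref{exp} with $\phi_j$ in place of
$\widehat q_j$, and we may assume that $\partial^\alpha\phi_j\ll(1+|\xi|)^A$.
Conjugation by $\delta_{-1}$ multiplies $L_j$ by $(-1)^j$. Therefore
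$\phi_1\circ\delta_{-1}=-\phi_1$.

Next we show that the $\phi_j$ are Schwartz functions. Let $|\xi|$ be large. By
\eqref{rho} and \eqref{decay}, $\partial^\alpha\varphi_N(\xi)\ll|\xi|^{-B}$ for
all $N\ge|\xi|^3$. Let $j\le2$, and suppose that $\partial^\alpha\phi_i$
decreases rapidly for $i<j$. Then \eqref{exp} yields
\[
\partial^\alpha\phi_j(\xi)\ll h^{-j}|\xi|^{-B}+h|\xi|^A .
\]
Choose $N$ with $h\asymp|\xi|^{-B/3}$. Since $B$ is arbitrary,
$\partial^\alpha\phi_j$ decreases rapidly too. Thus $\phi_j=\widehat q_j$ with
Schwartz functions $q_j$.

Finally, \eqref{low} follows from \eqref{exp} if $(1+|\xi|)^{A+B}\le\sqrt N$.
Otherwise we bound the three terms of $R_N$ separately, using \eqref{rho} and
\eqref{decay} with a larger exponent.
\end{proof}

Put $\gamma=1+m/2$ and
\[
\Theta(\xi)=\biggl(\frac{1+|\eta|}{1+|u|}\biggr)^{\gamma},\qquad
w(y)=(1+|y|^2)^{-M}.
\]

\begin{lemma}\label{ball}
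Let $p$ satisfy the conditions of Theorem~\ref{main}. If the integer $M$ is
large enough, then the functions $g_r=w\,\I\{p\le r\}$ satisfy
$\widehat g_r\ll\Theta$ uniformly in $r>0$.
\end{lemma}

\begin{proof}
The set $\Omega=\{p\le1\}$ is compact and has a smooth boundary. For some $k$ and
all smooth $a$,
\begin{equation}\label{stat}
\int_\Omega a(y)\e\{\langle\xi,y\rangle\}\,dy\ll\|a\|_{C^k(\Omega)}\,\Theta(\xi).
\end{equation}
This is trivial if $|\eta|>c|u|$ or $|u|\le1$. In the remaining case, repeated
use of the divergence theorem reduces the integral, up to a negligible error, to
surface integrals multiplied by $\mathcal O(|\xi|^{-1})$. A smooth compactly
supported density on a hypersurface with at least $m$ nonzero principal
curvatures has Fourier transform $\mathcal O(|\xi|^{-m/2})$; see Littman (1963).
This applies near the points with normal in $V_1$. On the rest of the surface the
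phase has no critical points, provided that $c$ is small. This proves
\eqref{stat}.

We have
\[
\widehat g_r(\xi)=r^D\int_\Omega w(\delta_ry)\e\{\langle\delta_r\xi,y\rangle\}\,dy.
\]
If $r\le1$, the assertion follows from \eqref{stat}, since
$\Theta(\delta_r\xi)\le r^{-\gamma}\Theta(\xi)$ and $\gamma\le D$.

Let $r>1$, so that $\Theta(\delta_r\xi)\le r^{s\gamma}\Theta(\xi)$. Take a smooth
$\chi$ supported in the interior of $\Omega$ and equal to one near $0$. The
$C^k$ norm of $(1-\chi)\,w\circ\delta_r$ on $\Omega$ is $\mathcal O(r^{sk-2M})$.
By \eqref{stat}, this part of the amplitude contributes $\mathcal O(\Theta)$ if
$2M\ge D+sk+s\gamma$. The other part is the Fourier transform of
$w\cdot\chi\circ\delta_{1/r}$. Each derivative of this function is bounded in
$L^1$ uniformly in $r$, so its transform is
$\mathcal O((1+|\xi|)^{-\gamma})=\mathcal O(\Theta)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

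Let $\mu$ be the distribution of $Y_N$, and let $\nu$ be the signed measure with
density $q_0+hq_1$. A gauge need not be Lipschitz at $0$, so we replace it by
\[
F=p^s(1+p)^{1-s},
\]
which is an increasing function of $p$. By homogeneity,
$|\nabla p|\ll\max\{1,p^{1-s}\}$, while $dF/dp\asymp\min\{1,p^{s-1}\}$. Hence $F$
is Lipschitz in the Euclidean metric. The image of $|\nu|$ under $p$ has a
density $\mathcal O(r^{D-1}(1+r)^{-B})$, and $D\ge s$. Therefore
\begin{equation}\label{nu}
|\nu|\{|F-x|\le\varepsilon\}\ll\varepsilon\qquad\text{for all }x\text{ and }\varepsilon>0.
\end{equation}

Fix an even Schwartz probability density $K$ such that $K(0)>0$ and $\widehat K$
is supported in the unit ball. Put $T=c_0N$, $K_T(y)=T^nK(Ty)$ and
\[
J=\sup_x\biggl|\int\bigl(\I\{F\le x\}*K_T\bigr)\,d(\mu-\nu)\biggr|.
\]
Since $F$ is Lipschitz, we have, with a constant $C$,
\begin{align*}
\I\{|F-x|\le1/T\}&\ll\I\{x-C/T<F\le x+C/T\}*K_T,\\
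\bigl|\I\{F\le x\}-\I\{F\le x\}*K_T\bigr|&\ll(1+T|F-x|)^{-2}.
\end{align*}
The first inequality and \eqref{nu} give $\mu\{|F-x|\le1/T\}\ll T^{-1}+J$ for
all $x$. We now integrate the second against $\mu+|\nu|$, dividing the range of
$F$ into intervals of length $1/T$. The result is
\begin{equation}\label{smooth}
\sup_r\bigl|(\mu-\nu)\{p\le r\}\bigr|\ll N^{-1}+J.
\end{equation}

The Fourier transform of $w^{-1}\cdot((\mu-\nu)*K_T)$ is
$(1-\nabla^2)^M\bigl(R_N\widehat K(\cdot/T)\bigr)$. By Parseval's identity and
Lemma~\ref{ball},
\[
J\ll\sum_{|\alpha|\le2M}\int_{|\xi|\le T}\Theta(\xi)\,|\partial^\alpha R_N(\xi)|\,d\xi.
\]
By \eqref{low}, the region $|u|\le c_0\sqrt N$ contributes $\mathcal O(N^{-1})$.
In its complement, so do the Schwartz functions $\widehat q_0$ and
$\widehat q_1$. To the remaining term we apply \eqref{decay} and integrate over
$\eta$. Then we cover $V_1$ by the cubes of side $\sqrt N$ centered at the points
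$\sqrt Nk$, $k\in\Z^d$, and use Lemma~\ref{space}. We obtain
\[
J\ll N^{-1}+N^{-\gamma/2}\sum_{k\in\Z^d,\ |k|\ll\sqrt N}(1+|k|)^{-\gamma}.
\]
The last term is
\[
\mathcal O(N^{-\gamma/2})\ \text{ if }\gamma>d,\qquad
\mathcal O(N^{-\gamma/2}\log N)\ \text{ if }\gamma=d,\qquad
\mathcal O(N^{d/2-\gamma})\ \text{ if }\gamma<d.
\]
The condition $m\ge d$ means that $\gamma\ge1+d/2\ge2$, and $\gamma>2$ if
$m\ge3$. In view of \eqref{smooth}, the theorem follows. \qed

\medskip
\textit{The order $N^{-1}$ is attained.} Let $p$ be the Kor\'anyi norm on a
Heisenberg group, so that $p^4$ is a polynomial. Suppose that
$\liminf N\Delta_N=0$. For $g\in C_c^\infty(\R)$, Fourier inversion and
\eqref{exp} then give $\int g(p^4)q_2\,dy=0$. Consequently $\int p^4q_2\,dy=0$.
By \eqref{exp} at $\xi=0$, this integral is the coefficient of $N^{-1}$ in
$\E p(Y_N)^4$. Now let $X^{(2)}=\pm\sigma$ with equal probabilities,
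independently of $X^{(1)}$. The dependence of $\E p(Y_N)^4$ on $\sigma$ is
through the single term $c\sigma^2/N$. Thus $\liminf N\Delta_N>0$ for all
$\sigma\ge0$ with at most one exception.

\section{Proof of the lower bound in Theorem \ref{T2}}\label{s5}

After rescaling the scalar product, $\{p\le1\}$ is the unit ball of $\R^3$. The
Fourier transform of $\I\{p\le r\}$ is then $r^4b(|\delta_r\xi|)$, where
\[
b(t)=4\pi t^{-3}(\sin t-t\cos t).
\]
Let $X^{(2)}=0$, and let $X^{(1)}$ be uniformly distributed on
$\{0,\pm e_1,\pm e_2\}\subset\Z^2$. Then $\varphi_N$ is periodic in $u$ with
respect to $2\pi\sqrt N\Z^2$, and $\rho(u)\asymp|u|$ on the whole square
$\mathcal C=[-\pi\sqrt N,\pi\sqrt N]^2$.

For each $l$, the set of real $t$ such that all numbers $t|k|$, $k\in\Z^2$,
$|k|\le l$, are within $1/l$ of an integer has bounded gaps. Hence there is a
sequence $r_N\to1$ such that
\begin{equation}\label{rec}
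\sqrt N\,r_N|k|\to0\pmod1\qquad\text{for every }k\in\Z^2.
\end{equation}
Fix an even probability density $\kappa\in C_c^\infty(\R)$ with
$\widehat\kappa\ge0$. For a fixed $H\ge2$, put
\[
f_N(y)=\int\kappa(t)\,\I\bigl\{p(y)\le r_N+t/(H\sqrt N)\bigr\}\,dt.
\]
For $r$ near $1$, the derivative of $|\delta_r\xi|$ in $r$ is $\asymp|\xi|$, and
the higher derivatives are $\mathcal O(|\xi|)$. Integration by parts in $t$ gives
\begin{equation}\label{fn}
\widehat f_N(\xi)\ll(1+|\xi|)^{-2}\bigl(1+|\xi|/(H\sqrt N)\bigr)^{-B},
\end{equation}
with a constant independent of $H$. Since $\int f_Nq_1\,dy=0$, we have
\[
N\Delta_N\ge\frac N{(2\pi)^3}\biggl|\int\widehat f_NR_N\,d\xi\biggr|.
\]

Let $N\to\infty$. By \eqref{fn}, the region $|\eta|>c_0N$ contributes $o(1)$ to
the right-hand side. In the rest, the region $u\in\mathcal C$ contributes
$\mathcal O(1)$ uniformly in $H$, by \eqref{low} and \eqref{decay}. For
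$u\notin\mathcal C$ we may replace $R_N$ by $\varphi_N$, with an error $o(1)$.

Write $u=2\pi\sqrt Nk+u'$, where $k\ne0$ and $u'\in\mathcal C$. For fixed $k$,
$u'$ and $\eta$, the formula for $b$ and \eqref{rec} give
\[
N\widehat f_N(u,\eta)\to
-\frac{\widehat\kappa(2\pi|k|/H)}{\pi|k|^2}\cos\frac{\langle u',k\rangle}{|k|},
\qquad \varphi_N(u,\eta)\to\widehat q_0(u',\eta).
\]
Bounds \eqref{fn} and \eqref{decay} provide a majorant which is summable in $k$
and integrable in $(u',\eta)$. By dominated convergence and Fourier inversion,
\[
\liminf_{N\to\infty}N\Delta_N\ge
\sum_{k\ne0}\frac{\widehat\kappa(2\pi|k|/H)}{\pi|k|^2}\,q_0(k/|k|,0)-\mathcal O(1).
\]
Here $Y$ consists of a planar Brownian motion and a multiple of its L\'evy area.
By L\'evy's formula, the conditional characteristic function of the area, given
the endpoint, is positive. Hence $q_0(x,0)>0$ for all $x$. The sum is therefore
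$\gg\log H$ for large $H$. Since $H$ is arbitrary, $N\Delta_N\to\infty$. \qed

\section{Polynomial phases and unitary representations}\label{s6}

Let $2\le j\le s$. A real polynomial of degree at most $j$ on $\G$ has the form
\begin{equation}\label{poly}
P(y)=P(0)+\langle a,y^{(1)}\rangle+\langle\zeta,y^{(j)}\rangle
+P_0(y^{(1)},\ldots,y^{(j-1)}).
\end{equation}

\begin{lemma}\label{weyl}
There is $c_1>0$ with the following property. Let $A$ be fixed. Suppose that
$1\le|\zeta|\le c_1\ell^{j/2}$ and that the coefficients of $P_0$ are
$\mathcal O(|\zeta|^A)$. Then, uniformly in $a$ and $\ell$,
\[
\E\e\{P(Y_\ell)\}\ll|\zeta|^{-B}.
\]
\end{lemma}

\begin{proof}
Passing to a quotient group, we may assume that $j=s$, so that $V_j$ is central.
Write $y'$ for the first $j-1$ components of $y$. Consider the Hilbert space of
functions on $\G$ such that
\[
f(yz)=\e\{\langle\zeta,z\rangle\}f(y)\quad\text{for }z\in V_j,\qquad
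\|f\|^2=\int|f|^2\,dy'<\infty.
\]
Right translations define a unitary representation $\pi$ on it. The operator
$\mathcal T=\E\pi(\delta_{\ell^{-1/2}}X)$ is a contraction. We claim that
\begin{equation}\label{norm}
\|\mathcal T^\ell\|\ll\exp\{-c|\zeta|^{2/j}\}.
\end{equation}

Let $k=\lfloor\ell(c_1/|\zeta|)^{2/j}\rfloor$, so that $1\le k\le\ell$. Let $g,g'$
be independent copies of $\delta_{\ell^{-1/2}}(X_1\cdots X_k)$, and let
$a_1,\ldots,a_j$ be independent copies of $g^{-1}g'$. For a unit vector $v$,
\[
\E\|\pi(a_i^{\pm1})v-v\|^2=\E\|\pi(g)v-\pi(g')v\|^2=2\bigl(1-\|\mathcal T^kv\|^2\bigr).
\]
The iterated group commutator of $a_1,\ldots,a_j$ is a word of bounded length in
the $a_i^{\pm1}$. It is central, and $\pi$ maps it to the scalar $\e\{Z\}$, where
\[
Z=\bigl\langle\zeta,[a_1^{(1)},[a_2^{(1)},\ldots,[a_{j-1}^{(1)},a_j^{(1)}]\ldots]]\bigr\rangle.
\]
The triangle inequality now gives
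\begin{equation}\label{comm}
\E|\e\{Z\}-1|^2\ll1-\|\mathcal T^kv\|^2.
\end{equation}

The variable $Z$ is a multilinear form in independent centered vectors. Since
the $j$-fold brackets span $V_j$, condition \eqref{ass} implies that
\[
\E Z^2\asymp|\zeta|^2(k/\ell)^j\asymp c_1^2,\qquad \E Z^4\ll c_1^4,
\]
with constants independent of $c_1$. We have $|\e\{Z\}-1|^2\ge Z^2-Z^4/12$. So,
if $c_1$ is fixed small enough, the left-hand side of \eqref{comm} is bounded
away from zero. Thus $\|\mathcal T^k\|\le1-c$, and \eqref{norm} follows.

It remains to pass to a pointwise bound. Let $\chi$ be a smooth compactly
supported function which equals one near $0$, with $0\le\chi\le1$. Put
\[
f(y)=\e\{P(y)\}\chi(y'/|\zeta|),\qquad
\Phi(x)=\mathcal T^\ell f(x)=\E f(xY_\ell).
\]
Then $\|f\|\ll|\zeta|^n$. By Lemma~\ref{mom},
$\Phi(0)=\E\e\{P(Y_\ell)\}+\mathcal O(|\zeta|^{-B})$. Since
$(xy)^{(1)}=x^{(1)}+y^{(1)}$, differentiation of
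$\e\{-\langle a,x^{(1)}\rangle\}\Phi(x)$ produces no factor $a$. Using
Lemma~\ref{mom} again, we see that $|\Phi|$ has Lipschitz constant
$\mathcal O(|\zeta|^{A+1})$ on the unit ball. Hence $|\Phi|\ge|\Phi(0)|/2$ on a
ball of radius $c|\Phi(0)||\zeta|^{-A-1}$, and
\[
|\Phi(0)|^{n+2}\ll|\zeta|^{(A+1)n}\|\Phi\|^2.
\]
An application of \eqref{norm} completes the proof.
\end{proof}

\section{Bounds for the characteristic function}\label{s7}

The following lemma implies \eqref{decay}. We select a layer whose frequency
dominates those of the higher layers, and remove the latter by Taylor's formula
on a short part of the walk. The resulting polynomial factors are treated by
splitting that part into blocks. For sums, this device goes back to G\"otze
(1979); see also Bentkus and G\"otze (1997).

\begin{lemma}\label{key}
Let $c_0\le c_1/2$, and let $\Pi$ be a polynomial on $\G$. For all $u$ and
$|\eta|\le c_0N$,
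\[
\E\,\Pi(Y_N)\e\{\langle\xi,Y_N\rangle\}\ll(1+\rho(u)+|\eta|)^{-B}.
\]
\end{lemma}

\begin{proof}
Put $\lambda_1=\rho(u)$, $\lambda_j=|\xi^{(j)}|$ for $j\ge2$, and
$\lambda=\max_j\lambda_j\le N$. By Lemma~\ref{mom}, we may assume that $\lambda$
is large. Set $\theta=1/(4s)$. Let $j$ be the largest index for which
$\lambda_j\ge\lambda^{\theta^{j-1}}$, and write $\Lambda=\lambda_j$. Then
\begin{equation}\label{dom}
\lambda\le\Lambda^{\theta^{1-s}},\qquad
|\xi^{(i)}|\le\Lambda^\theta\quad\text{for }i>j.
\end{equation}
It is therefore enough to prove the bound $\mathcal O(\Lambda^{-B})$.

Choose integers $k\ge B/\theta$ and $l>ks+\deg\Pi$. Put
\[
\ell=\lceil N\Lambda^{-2\theta}\rceil,\qquad
\tau=(\ell/N)^{1/2}\asymp\Lambda^{-\theta}.
\]
Since $\Lambda$ is large, $l\ell\le N$. Thus
\[
Y_N=UV,\qquad U=\delta_\tau(W_1\cdots W_l),
\]
where $W_1,\ldots,W_l,V$ are independent and each $W_i$ is distributed as
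$Y_\ell$. All their moments are bounded, by Lemma~\ref{mom}.

Write $\langle\xi,UV\rangle=P_V(U)+R_V(U)$, where $P_V$ contains the monomials of
degree at most $j$ in $U$, and $R_V$ contains the others. The latter come from
the layers $i>j$ and have degree at least two. By \eqref{dom}, $R_V(U)$ is a
polynomial of degree at most $s$ in $W_1,\ldots,W_l$, with coefficients
\[
\mathcal O\bigl(\Lambda^\theta\tau^2(1+|V|)^s\bigr)
=\mathcal O\bigl(\Lambda^{-\theta}(1+|V|)^s\bigr).
\]
Replace $\e\{R_V(U)\}$ by its Taylor polynomial of order $k-1$. This changes the
expectation by $\mathcal O(\Lambda^{-k\theta})=\mathcal O(\Lambda^{-B})$.

The product of this Taylor polynomial and $\Pi(UV)$ is a sum of $\mathcal O(1)$
monomials in $W_1,\ldots,W_l$, with coefficients bounded by a polynomial in
$|V|$. Each monomial has degree less than $l$, and hence does not involve some
$W_{i_0}$. We condition on $V$ and on all $W_i$ with $i\ne i_0$. With a further
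error $\mathcal O(\Lambda^{-B})$, we may assume that their Euclidean norms do not
exceed $\Lambda^{\theta/s}$. It remains to show that, on this event,
\begin{equation}\label{goal}
\E_{W_{i_0}}\e\{P_V(U)\}\ll\Lambda^{-B}.
\end{equation}

By \eqref{bch} and \eqref{dom}, $P_V(U)$ is a polynomial of degree at most $j$ in
$W_{i_0}$, in which the coefficient of $W_{i_0}^{(j)}$ is
\[
\zeta=\tau^j(\xi^{(j)}+\xi'),\qquad|\xi'|\ll\Lambda^{2\theta}\le\Lambda^{1/4}.
\]

\textit{The case $j=1$.} The phase is affine in $W_{i_0}^{(1)}$. By \eqref{rho},
$\rho(u+\xi')\ge\Lambda/2$. The modulus of the expectation in \eqref{goal} equals
\[
\bigl|\psi(h(u+\xi'))\bigr|^\ell\le\exp\bigl\{-\tau^2\rho(u+\xi')^2/2\bigr\}
\le\exp\{-c\Lambda^{2-2\theta}\}.
\]

\textit{The case $j\ge2$.} Now $|\zeta|\asymp\tau^j\Lambda\gg\Lambda^{3/4}$ and
$|\zeta|\le2c_0\tau^jN\le c_1\ell^{j/2}$. In the representation \eqref{poly} of
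the phase, the vector $u$ enters only the constant term and the coefficient $a$.
By \eqref{dom}, the other coefficients are bounded by a fixed power of $\Lambda$,
and hence of $|\zeta|$. Lemma~\ref{weyl} gives \eqref{goal}.
\end{proof}

\end{document}
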